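\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Oo}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\Aa}{\mathfrak A}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\rv}{\mathrm{rv}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}

\title{The Structure of Interpretable Groups in Henselian Valued Fields of Equicharacteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
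\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a henselian valued field of equicharacteristic zero whose value group is divisible or a $\mathbb Z$-group. We show that every group interpretable in $K$ has a finite subnormal series in which each factor is a definable subquotient of an algebraic group or is internal to a leading term sort. Nothing is assumed about the group or the residue field. This settles, in residue characteristic zero, a form of a problem of Hrushovski and Rideau-Kikuchi. The proof attaches a tangent module to an imaginary by letting derivations of a Hahn field act on it. For abelian groups, this leads to a version of Rosenlicht's theorem on generalized Jacobians.
\end{abstract}

Hrushovski and Rideau-Kikuchi \cite{HR} studied groups interpretable in algebraically closed valued fields through their stably dominated subgroups. Mutlu and Wang \cite{MW} carried part of that theory to henselian fields of equicharacteristic zero. Assuming $\mathrm{NTP}_2$, they relate residually dominated groups in the valued field sort to algebraic groups and to groups in the residue field. A general interpretable group has no generic type and does not live in the valued field sort. The second problem in the introduction of \cite{HR} asks whether it is nevertheless a tower of groups that come from algebraic groups.

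In this paper, we construct such towers. Definable means interpretable with parameters, and $\RV_N$ is the sort $K/(1+\mm^N)$. An \emph{algebraic subquotient} is a group definably isomorphic to $P/Q$, where $Q\lhd P$ are definable subgroups of the $K$-points of an algebraic group. A group is \emph{$\RV_N$-internal} if it is a definable image of a subset of some $\RV_N^l$. We call $G$ a \emph{tower} if there are definable subgroups $1=G_0\lhd G_1\lhd\dots\lhd G_r=G$ such that each $G_{i+1}/G_i$ is an algebraic subquotient or is $\RV_N$-internal for some $N$.

\medskip\noindent\textbf{Theorem \ref{main}.} \emph{Let $K$ be a nontrivially valued henselian field of equicharacteristic zero whose value group is divisible or a $\mathbb Z$-group. Then every group interpretable in $K$ is a tower.}\medskip

This covers algebraically closed valued fields of residue characteristic zero, real closed valued fields, and $k((t))$ for every field $k$ of characteristic zero. It also gives a uniform statement for local fields.

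\medskip\noindent\textbf{Corollary \ref{local}.} \emph{The groups in a uniformly interpretable family are towers, of bounded length and complexity, in all non-archimedean local fields of sufficiently large residue characteristic.}\medskip

Our formulation differs from that of \cite{HR} in three ways. The series is subnormal rather than normal. We take quotients of definable subgroups of algebraic groups, and not only of algebraic groups. We also allow $\RV_N$-internal factors, which account for the groups interpretable in the residue field and the value group. Positive residue characteristic and other value groups are not treated.

Earlier results concern special classes of groups. Abelian groups in algebraically closed valued fields are shown in \cite{HR} to be extensions of a value group part by a limit of stably dominated groups. Acosta and Hils \cite{AH} classify one-dimensional commutative definable groups in algebraically closed and pseudo-local fields. Halevi, Hasson and Peterzil \cite{HHP} describe definably semisimple interpretable groups in V-minimal, power bounded $T$-convex and $p$-adically closed fields. Gismatullin, Halupczok and Macpherson \cite{GHM} treat simple groups in the field sort. Wang \cite{Wa} maps connected components of definably amenable groups in tame fields to algebraic groups, with purely imaginary kernel. Much of our work concerns the purely imaginary groups, such as those that resemble $\mathrm{SL}_2(\mm/a\Oo)$ or $E(\mm/a\Oo)$ for an elliptic curve $E$.

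Some ideas are borrowed. Lemma \ref{absorb} adapts the bounded weight argument of \cite{HR}. The adjoint action on an infinitesimal subgroup, and the observation that small imaginary subgroups are abelian and normal, are used in \cite{HHP}. We do not use elimination of imaginaries.

Section \ref{s1} collects preliminaries. Section \ref{s2} introduces tangent modules, and Section \ref{s3} studies families of maps of bounded depth. Section \ref{s4} treats abelian groups, and Section \ref{s5} the general case.

\section{Preliminaries}\label{s1}

We fix the complete theory $T$ of a field as in Theorem \ref{main}, with valuation ring $\Oo$, maximal ideal $\mm$, residue field $k$ and value group $\Gamma$. Put $\RV=\RV_1$. Every definable set is a definable image of a subset of some $K^n$. Towers are closed under definable subgroups, quotients and extensions. Being a tower passes down to an elementary submodel over which the group is defined.

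Let $\pp=\bigcap_N\mm^N$ and $R=\Oo_\pp$. If $\Gamma$ is divisible, then $\pp=\mm$ and $R=\Oo$. Otherwise $R$ is obtained by inverting a uniformizer, and values of $R$ are taken modulo $\mathbb Z$. In an $\aleph_1$-saturated model, $\pp=\pp^2\ne0$ is the maximal ideal of $R$.

\subsection{Henselian Valued Fields}

\begin{fact}[\cite{Fl,vdD}]\label{qe}
\begin{enumerate}
\item[(i)] A formula in field variables $x$ and variables $\rho$ from the sorts $\RV_N$ is equivalent to a formula of the leading term sorts in $\rho$ and finitely many $\rv_{N'}P(x)$, with $P\in\mathbb Z[X]$. If $\rho$ is in $\RV$, one can take $N'=1$.
\item[(ii)] The field $k$ and the ordered group $\Gamma$ are purely stably embedded. In particular, definable subsets of $\Gamma$ have suprema and infima in $\Gamma\cup\{\pm\infty\}$.
\item[(iii)] A henselian subfield whose residue field and value group are elementary substructures is elementary. The henselization of a subfield lies in its definable closure.
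\end{enumerate}
\end{fact}

A tuple $a\in\Oo^n$ is \emph{generic} over a subfield $C$ if its residue is algebraically independent over the residue field of $C$. By Fact \ref{qe}, all elements of $a+\mm^n$ then have the same type over $C\cup\RV$. Here $\mm^n$ is a cartesian power, as it will be whenever tuples are involved.

\begin{lem}\label{taylor}
\begin{enumerate}
\item[(i)] Let $\mathfrak a$ be $\mm$ or $\pp$. Then $P(x+h)\in(1+\mathfrak a)P(x)$ for all $P\in C[X]$ if and only if $hP'(x)\in\mathfrak aP(x)$ for all $P\in C[X]$.
\item[(ii)] An element algebraic over $C$ lies in $\dcl(C\cup\RV)$.
\item[(iii)] Every definable subgroup of $(K^n,+)$ is closed under multiplication by $\mm$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) One direction is Taylor's formula. For the other, induction on the degree gives $P(x+h)-P(x)\in(1+\mathfrak a)hP'(x)$. (ii) By (i), distinct roots of an irreducible polynomial are separated by some $\rv P$. (iii) We may assume $n=1$. Let $a\neq0$ be in the subgroup. For some integer $q\neq 0$, the functions $\rv P$ in its definition are constant on $qa+a\mm$, so it contains $a\mm$.
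\end{proof}

We use two types over a model $M$. The type $p_\infty(s)$ says that $v(s)>\Gamma(M)$. The type $p_0(s)$, for divisible $\Gamma$, says that $v(s)$ is positive and infinitesimal over $\Gamma(M)$. Both also say that $s$ is an $N$-th power for all $N$. A \emph{tail} is a set of the form $\{x\in K^N: v(x)>\beta\}$, respectively $\{x\in K^N:0<v(x)<\beta\}$, where $K^N$ is the set of $N$-th powers.

\begin{lem}\label{types}
These types are complete and definable, and a formula belongs to the type if and only if it holds on a tail. For a compatible system of roots of a realization $s$, the field $M\langle s\rangle=\bigcup_NM(s^{1/N})^h$ is an elementary extension of $M$.
\end{lem}
\begin{proof}
The field $M\langle s\rangle$ is elementary by Fact \ref{qe}, and its isomorphism type does not depend on $s$. So the type is complete over every model. By compactness, one $N$ works for all instances of a given formula.
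\end{proof}

If $f$ takes values in an abelian group, write $\Delta(f,B)=f(B)-f(B)$.

\begin{lem}\label{absorb}
Let $A$ be an abelian group that is a $C$-definable image of a subset of $K^n$. Let $f_0,\dots,f_n:\Oo\to A$ be definable over $C\cup\RV$, let $a\in\Oo^{n+1}$ be generic over $C$, and put $B_j=a_j+\mm$. Then there is an $i$ such that
\[\textstyle\sum_jf_j(B_j)=f_i(x)+\sum_{j\ne i}f_j(B_j)\quad\text{for all }x\in B_i.\]
In particular, $\sum_j\Delta(f_j,B_j)=\sum_{j\ne i}\Delta(f_j,B_j)$.
\end{lem}
\begin{proof}
Let $c\in K^n$ map to $b=\sum f_j(a_j)$. The residue field of $C(c)$ has transcendence degree at most $n$ over that of $C$, so some $a_i$ is generic over $C(c)$. Hence $b\in f_i(x)+\sum_{j\ne i}f_j(B_j)$ for all $x\in B_i$. This is a property of $a$ over $C\cup\RV$, so it holds for every element of $\prod B_j$.
\end{proof}

\subsection{Hahn Fields}

Every model embeds elementarily in a Hahn field $\KK=k((t^\Gamma))$ with $\Gamma$ $\aleph_1$-saturated and $k$ $|\Gamma|^+$-saturated and strongly $|\Gamma|^+$-homogeneous \cite{vdD}. From now on we work in $\KK$. It is $\aleph_1$-saturated, since a $1$-type over a model is determined by the type of some $\rv(x-c)$ or by a chain of balls.

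A \emph{base} is a subfield $M=k_0((t^\Gamma))$ with $k_0\subseteq k$ and $|k_0|\le|\Gamma|$. Every countable set lies in a base, and bases are tacitly assumed to contain the parameters of the objects under discussion. A tuple $\xi\in k^n$ is \emph{independent} over $M$ if it is algebraically independent over $k_0$. Using a coheir and an automorphism of $k$, one obtains:
\begin{itemize}
\item[(H)] If $k_0\prec k$ and $\xi$ is independent over $M$, then the type of $\xi$ over $M$ has a realization in $k^n$ that is independent over any prescribed base.
\end{itemize}

\begin{fact}[\cite{FS,PC}]\label{modules}
\begin{enumerate}
\item[(i)] A family of cosets of $\Oo$-submodules of $\KK^n$ with the finite intersection property has a common point. A strictly contracting self-map of a closed ball of $\KK^n$ has a fixed point.
\item[(ii)] A finitely presented module $U$ over a valuation ring $R$ is a direct sum $\bigoplus R/r_iR$. Let $\gen(U)$ be its minimal number of generators. Every generating set contains one of size $\gen(U)$, and $\gen$ does not increase on passing to a finitely generated submodule. On torsion modules, the length $\sum v(r_i)$ is additive.
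\end{enumerate}
\end{fact}

\section{Tangent Modules}\label{s2}

\subsection{Derivations Acting on Imaginaries}

An \emph{operator} on $\KK$ is a sum $E=\sum t^\gamma E_\gamma$ with well-ordered support, where the $E_\gamma:k\to k$ are additive and act on coefficients. Let $v(E)$ be the least element of the support. By Neumann's lemma \cite{Ne}, the words in finitely many operators of positive valuation form a summable family.

Let $\DD$ be the $R$-module of operators $D$ that are derivations and satisfy $t^{v(D)}\in R$, together with $0$. Let $\Aa$ be the group of operators $\sigma$ that are ring automorphisms and satisfy $v(\sigma-1)>0$. The series $\exp$ and $\log$ are inverse bijections between $\{D\in\DD:v(D)>0\}$ and $\Aa$, with $v(\log\sigma)=v(\sigma-1)$ (compare \cite{BK}). The group $\Aa$ fixes $\RV$ pointwise, and
\[v([\sigma,\tau]-1)\ge v(\sigma-1)+v(\tau-1).\]
We write $\DD(M)$ and $\Aa(M)$ for the $M$-linear elements.

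If $\xi$ is independent over $M$, extend it to a transcendence basis of $k$ over $k_0$, and let $\partial_{\xi_i}\in\DD(M)$ be the partial derivatives. When several jointly independent tuples occur, we use one basis containing them all. For $y\in\mm^n$, the Taylor series $\sigma_y=\sum y^\alpha\partial_\xi^\alpha/\alpha!$ is an element of $\Aa(M)$ that sends $\xi$ to $\xi+y$ and fixes the rest of the basis.

\begin{defn}
A derivation $D\in\DD$ \emph{kills} an imaginary $e$ if $\exp(uD)$ fixes $e$ for all $u\in\pp$. Let $\DD_e$ be the set of such $D$.
\end{defn}

\begin{prop}\label{submodule}
The set $\DD_e$ is an $R$-submodule of $\DD$. If $\sigma\in\Aa$ fixes $e$, then $\log\sigma\in\DD_e$.
\end{prop}
\begin{proof}
Let $e$ be the class $Y\subseteq\KK^n$ of $x$ under a $\emptyset$-definable equivalence relation. The set $Y$ is defined by an $\RV$-formula in finitely many $\rv P$, with $P\in\KK[X]$. Let operators act on the coefficients of polynomials. Then $\sigma Y$ is defined by the same formula in the $\rv(\sigma P)$. Since classes are equal or disjoint, we have:
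\begin{itemize}
\item[($\dagger$)] if $\sigma$ fixes $e$ and $\rv((\sigma P)(x))=\rv((\tau P)(x))$ for all these $P$, then $\tau$ fixes $e$.
\end{itemize}

Closure under $R$-multiples is clear. For sums, let $v(D_1),v(D_2)>0$, and suppose that the group $S$ generated by the $\exp(qD_i)$, $q\in\mathbb Q$, fixes $e$. It suffices to show that $\rho=\exp(D_1+D_2)$ fixes $e$.

For each $P$, consider the elements $(wP)(x)$, where $w$ is a word in $D_1,D_2$. If all of them vanish, we can ignore $P$. Otherwise their least valuation $\mu_P$ is attained by finitely many words. Let $N$ bound the lengths of these words. Let $U$ be the exponential of the free nilpotent Lie $\mathbb Q$-algebra of class $N$ on two generators. The one-parameter groups of the two generators generate $U$, since they generate its abelianization.

If $\sigma$ is the exponential of a Lie series in $D_1,D_2$, the coefficient of $t^{\mu_P}$ in $(\sigma P)(x)$ is a polynomial function of the image of the series in $U$. This function is nonzero, because $U$ spans the truncated free associative algebra. Choose $\sigma'\in S$ at which none of these functions vanishes, and $\sigma\in S$ such that $\rho\sigma$ and $\sigma'$ have the same image in $U$. By ($\dagger$), $\rho\sigma$ fixes $e$, and hence so does $\rho$.

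Now let $\sigma=\exp D$ fix $e$, and let $u\in\pp$. Put $\mu_P=\min_jv((D^jP)(x))$. For all but finitely many integers $q$, we have $v((\sigma^qP)(x))=\mu_P$ for each $P$. For $i\geq1$, the operator $(uD)^i$ is an $\mm$-linear combination of powers of $D$. So ($\dagger$) applies to $\sigma^q$ and $\exp(uD)\sigma^q$, and $\exp(uD)$ fixes $e$.
\end{proof}

We use the following without comment. If $D\in\DD(M)$ kills $e$ and $e'$, then it kills every element of $\dcl(M\cup\RV\cup\{e,e'\})$. It kills a field element $x$ if and only if $Dx=0$. Finally, $\DD_{\sigma e}=\sigma\DD_e\sigma^{-1}$ for $\sigma\in\Aa$.

\begin{lem}\label{flow}
Let $\xi\in k^n$ be independent over $M$, and let $0\neq\varepsilon\in M\cap R$. Let $D_1,\dots,D_n\in\DD(M)$ kill $e$ and satisfy $D_i\xi_j=\varepsilon\delta_{ij}$. For every $y\in\varepsilon\pp^n$ there is $u\in\pp^n$, with $v(u)=v(y/\varepsilon)$, such that $\tau=\exp(\sum u_iD_i)$ fixes $e$ and sends $\xi$ to $\xi+y$.
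\end{lem}
\begin{proof}
Every such $\tau$ fixes $e$ by Proposition \ref{submodule}. We have $(\tau\xi-\xi)/\varepsilon=u+\Phi(u)$, where $\Phi$ is a sum of terms that are multilinear of degree at least two in $u$. So $u\mapsto y/\varepsilon-\Phi(u)$ is a strict contraction of the ball $v(u)\ge v(y/\varepsilon)$.
\end{proof}

\subsection{Points and Depth}

\begin{defn}
A \emph{point} of a definable set $S$ over a base $M$ is an element $b=f(\xi)$, where $f$ is definable over $M\cup\RV$ and $\xi\in k^l$ is independent over $M$. If $l=1$, we call $(f,\xi)$ an \emph{arc}. The \emph{tangent module} of $b$ is $T_b=\DD(M)/(\DD(M)\cap\DD_b)$.
\end{defn}

The module $T_b$ is generated by the $\partial_{\xi_i}$. Moving some coordinates of $\xi$ into the base, which we call \emph{freezing} them, replaces $T_b$ by the submodule generated by the remaining derivatives. If $b,b'$ are points of a group with jointly independent coordinates, then $T_{bb'}$ is the sum of copies of $T_b$ and $T_{b'}$. For $z\in\Oo^l$, put
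\[\delta_i(f,z)=\inf\{v(y_i): y\in\mm^l,\ y_1=\dots=y_{i-1}=0,\ f(z+y)=f(z)\}.\]

\begin{lem}\label{points}
Let $b=f(\xi)$ be a point of $S$.
\begin{enumerate}
\item[(i)] The point $b$ lifts to a point along any definable surjection onto $S$. If $S$ is an image of a subset of $K^n$, then $\gen(T_b)\le n$.
\item[(ii)] The annihilator of $\partial_{\xi_i}$ in $T_b/\sum_{j>i}R\partial_{\xi_j}$ is $t^{\delta_i(f,\xi)}R$. Hence $T_b$ is finitely presented, and if it is torsion its length is $\sum\delta_i(f,\xi)$.
\item[(iii)] Let $0\ne u\in\mm\cap M$, and let $z$ be independent over a base containing $M$, $f$ and $\xi$. Then the tangent module of the point $f(\xi+uz)$ over that base is semilinearly isomorphic to $uT_b$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The relative algebraic closure of $M(k)$ in $\KK$ is an elementary submodel. Its tuples are points by Lemma \ref{taylor}(ii), and $b$ lies in its definable closure. If $x\in\KK^n$ is a point lifting $b$, then $T_b$ is a quotient of $T_x$, which embeds in $\KK^n$.

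(ii) Let $I$ be the annihilator and $\delta=\delta_i(f,\xi)$. If $c\in I$, some $c\partial_{\xi_i}+\sum_{j>i}c_j\partial_{\xi_j}$ kills $b$. Its exponentials show that $\delta\le v(uc)$ for all $u\in\pp$, so $c\in t^\delta R$.

Conversely, let $y$ be as in the definition of $\delta$. Then $\log\sigma_y$ kills $b$, vanishes on $\xi_j$ for $j<i$, and sends $\xi_i$ to a unit multiple of $y_i$. So $y_i\in I$. This finishes the proof unless $\Gamma$ is divisible and $\delta$ is finite, when we only get $t^\delta\mm\subseteq I$. In that case, for $0\neq u\in\mm$, consider the nonempty coset
\[\textstyle\{w\in\KK^l: w_{<i}=0,\ w_i=t^\delta,\ u\sum w_j\partial_{\xi_j}\in\DD_b\}.\]
These cosets form a chain, so they have a common point $w$. Since $\mm=\mm^2$, the derivation $\sum w_j\partial_{\xi_j}$ kills $b$.

(iii) Put $\sigma=\sigma_{uz}$. Then $\sum c_i\partial_{z_i}$ kills $\sigma b$ if and only if $\sum\sigma^{-1}(uc_i)\partial_{\xi_i}$ kills $b$.
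\end{proof}

Let $m(S)$ be the maximum of $\gen(T_b)$ and $d(S)$ the maximum of $\dim_\KK(T_b\otimes\KK)$, over all points $b$ of $S$. By the lemma, these numbers do not increase on passing to subsets or quotients. They can be computed over arbitrarily large bases.

The \emph{depth} of $g:\Oo\to S$ at $a$ is $\sup\{v(y):y\in\mm,\ g(a+y)\ne g(a)\}$, with $\sup\emptyset=0$. We call $g$ \emph{uniform} if its depth is the same at all $a\in\Oo$. By Lemmas \ref{flow} and \ref{points}(ii), an arc $(f,\xi)$ of depth $\delta$ has tangent module $R/t^\delta R$. For $0\ne u\in\mm$, the map $y\mapsto f(\xi+uy)$ is then uniform of depth $\max(\delta-v(u),0)$, because all elements of $\xi+\mm$ are conjugate under $\Aa(M)$.

A \emph{presentation} of $S$ is a definable surjection $\pi$ from a subset of $K^j\times\RV_N^l$ onto $S$. Its \emph{lines} are those maps $y\mapsto\pi(x',a+\varepsilon y,\rho)$ that are defined on all of $\Oo$, where $x'\in K^{j-1}$. An arc \emph{of} a map $g$ is a pair $(g,\xi)$ with $\xi$ independent over a base containing the parameters of $g$.

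\begin{lem}\label{descent}
Suppose that $j\ge1$ and that all arcs of all lines, over sufficiently large bases, have zero tangent module. Then $S$ has a presentation with $j-1$ field variables. Consequently, if $m(S)=0$, then $S$ is $\RV_N$-internal for some $N$.
\end{lem}
\begin{proof}
Let $C$ be generated by $x'$ and the parameters of $\pi$. Suppose that $\rv_NP(x)=\rv_NP(x+h)$ for all $N$ and all $P\in C[X]$. By Lemma \ref{taylor}(i) and saturation, there is $\varepsilon$ such that $h\in\varepsilon\pp$ and $\varepsilon P'(x)\in\pp P(x)$ for all $P$. So all elements of $x+\varepsilon\Oo$ have the same type over $C\cup\bigcup_N\RV_N$.

If $\pi(x',x,\rho)$ is defined, this ball gives a line. At an independent $a$, the line is constant on $a+\pp$. Thus $\pi(x',\cdot,\rho)$ is constant on $x+\varepsilon a+h\Oo$, and by equality of types also on $x+h\Oo$. By compactness, $\pi(x',x,\rho)$ depends only on $x'$, $\rho$ and finitely many $\rv_{N'}P(x',x)$.
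\end{proof}

\section{Families of Bounded Depth}\label{s3}

Let $G$ be a definable group that is an image of a subset of $K^n$. A definable family $\FF$ of maps $\Oo\to G$ is \emph{admissible} if it is closed under left and right translation, inversion, and the substitutions $y\mapsto a+uy$ with $a,u\in\Oo$. Every definable family generates an admissible one. An \emph{$\FF$-point} is a point $f_1(\xi_1)\cdots f_l(\xi_l)$ with $f_i\in\FF$ defined over the base.

Let $\gamma(\FF)$ be the supremum of the depths of the uniform members. If it is finite, we call $\FF$ \emph{bounded}. In that case $t^{\gamma(\FF)}$ annihilates $T_b$ for every $\FF$-point $b$, by the remarks on depth above.

\subsection{Almost Maximal Points}

\begin{prop}\label{max}
Let $\FF$ be admissible and bounded, and let $0\ne\varepsilon\in\pp$. There is a product $F(z)=f_1(z_1)\cdots f_n(z_n)$ of members of $\FF$ with the following property. If $b=h(\xi)$ is an $\FF$-point and $(\xi,z)$ is independent, then for each $i$ there is $E_i\in\sum_jR\partial_{z_j}$ such that $\varepsilon\partial_{\xi_i}+E_i$ kills $b^{-1}F(z)$. The map $F$ can be chosen over any model over which $\FF$ and $\varepsilon$ are defined.
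\end{prop}
\begin{proof}
Choose $\varepsilon_1\in\pp$ with $\varepsilon\in\varepsilon_1^{n+1}\Oo$. Put $\ell(F,z)=\sum_i\delta_i(F,z)$. Consider the products $F$ of $n$ members for which $\ell(F,z)$ is the same for all $z\in\Oo^n$. The resulting values form a bounded definable subset of $\Gamma$. Choose $F$ whose value is within $v(\varepsilon_1)$ of the supremum $\ell_0$.

By freezing, we may assume that $\xi$ is a single element. The module $U=T_{b^{-1}F(z)}$ is generated by $n$ of the $n+1$ partial derivatives. Freezing the remaining coordinate gives a product $F'$ of $n$ members and a point $F'(z')$ with tangent module $U$.

Put $F''(y)=F'(z'+\varepsilon_1y)$. The tuples $z'+\varepsilon_1y$ are conjugate, so $\ell(F'',y)$ is constant. It is at least $\ell(F',z')-nv(\varepsilon_1)$, directly from the definition of $\delta_i$. Hence $U$ has length at most $\ell_0+nv(\varepsilon_1)$. So $U/T_{F(z)}$ has length at most $(n+1)v(\varepsilon_1)$ and is annihilated by $\varepsilon$.
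\end{proof}

Fix such $\FF$, $\varepsilon$ and $F$, and put $\gamma=\gamma(\FF)$. For $w\in\pp$, let $\VV(w)$ be the set of $g\in G$ such that
\[gF(z)\in F(z+w\mm^n)\]
for all $z\in\Oo^n$ whose residue lies outside some hypersurface. By saturation of $k$, it is equivalent to ask this for all $z\in k^n$ independent over some base. The set $\VV(w)$ is closed under products.

\begin{lem}\label{deep}
\begin{enumerate}
\item[(i)] If $h(\xi)$ is an $\FF$-point and $y\in\varepsilon^2w\Oo^l$, then $h(\xi+y)h(\xi)^{-1}\in\VV(w)$.
\item[(ii)] All conjugates of elements of $\VV(\varepsilon^2w)$ lie in $\VV(w)$.
\item[(iii)] If $w^2\in t^\gamma\pp$, then the elements of $\VV(w)$ commute.
\item[(iv)] If $w^2\in t^\gamma\pp$ and $(f,a)$ is an arc of a member of $\FF$, then $y\mapsto f(a+y)f(a)^{-1}$ is a homomorphism on $\varepsilon^2w\Oo$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Lemma \ref{flow} gives $\tau$ that fixes $h(\xi)^{-1}F(z)$, sends $\xi$ to $\xi+y$, and has $v(\tau-1)>v(w)$. So $h(\xi+y)h(\xi)^{-1}F(z)=F(\tau z)$.

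(ii) Write $g=F(z+y)F(z)^{-1}$ with $z$ independent over a base containing $g$ and $c$. Apply (i) to the $\FF$-point $cF(z)$.

(iii) Let $g,h\in\VV(w)$, and let $b=F(z)$ over a base containing them. There are $\sigma,\tau$ fixing this base, with $v(\sigma-1),v(\tau-1)\ge v(w)$, such that $\sigma b=gb$ and $\tau b=hb$. The logarithm of their commutator lies in $t^\gamma\pp\DD$, so the commutator fixes $b$. Thus $hgb=\sigma\tau b=\tau\sigma b=ghb$.

(iv) Let $y,y'\in\varepsilon^2w\Oo$, $g=f(a+y')f(a)^{-1}$ and $b=F(z)$. As in (i), $g=\tau(b)b^{-1}$. Let $\sigma$ be the Taylor automorphism that sends $a$ to $a+y$ and fixes $z$. As in (iii), $\sigma\tau b=\tau\sigma b=\tau b$, so $\sigma g=g$. Also $\sigma y'-y'\in t^\gamma\pp$, and $f$ is constant on the cosets of $t^\gamma\pp$ in $a+\mm$. Hence $g=\sigma g=f(a+y+y')f(a+y)^{-1}$.
\end{proof}

\subsection{Reduced Groups}

We call $G$ \emph{reduced} if every definable homomorphism $(K,+)\to G$ is injective or trivial.

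\begin{lem}\label{nonreduced}
Let $\lambda:K\to G$ be a definable homomorphism that is neither injective nor trivial. Then $\lambda(K)$ lies in a definable abelian normal subgroup. Moreover, $m(G/H)<m(G)$ for every definable normal subgroup $H\supseteq\lambda(K)$.
\end{lem}
\begin{proof}
By Lemma \ref{taylor}(iii), the kernel is bounded and contains a ball. So $\lambda_\beta(y)=\lambda(t^{-\beta}y)$ is uniform of depth $\beta+\beta_0$, for a constant $\beta_0$ and all large $\beta$. Given two conjugates of elements of $\lambda(K)$, apply Lemma \ref{deep}(i) and (iii) to the family generated by $\lambda_\beta$, with $\beta$ very large. This shows that they commute. If $X$ is the set of all these conjugates, then $Z(C_G(X))$ is the required subgroup.

Let $b$ be a point of $G$, and let $U$ be the tangent module of $\lambda_\beta(a)b$, with $a$ a further independent coordinate. For large $\beta$, the image $\omega$ of $\partial_a$ does not lie in $T_b$, whose torsion has bounded exponent. Since $U=T_b+R\omega$, we get $\omega\notin\pp U$. So $\gen(U/R\omega)<m(G)$, and $T_{Hb}$ is a quotient of $U/R\omega$.
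\end{proof}

\begin{lem}\label{reduced}
If $G$ is reduced, then in any definable family of maps $\Oo\to G$ the finite depths of uniform members are bounded.
\end{lem}
\begin{proof}
Suppose not. Let $g$ be a uniform member of large finite depth $\gamma$. Apply Lemma \ref{deep}(iv) to the family generated by $g$, with $v(\varepsilon)$ about $\gamma/100$ and $v(w)$ about $3\gamma/5$. We get a homomorphism $y\mapsto g(a+\varepsilon^2wy)g(a)^{-1}$ of finite depth at least $\gamma/3$. Fix $0\ne r_0\in\mm$. After rescaling, we have a definable family of homomorphisms $\lambda:\rho^{-1}\Oo\to G$ that are trivial on $\Oo$ and nontrivial on $r_0^{-2}\Oo$, with $v(\rho)$ unbounded.

Let $0\ne r\in\Oo$ and $0\ne\varepsilon\in\pp$. Apply Proposition \ref{max} to the family generated by the maps $y\mapsto\lambda(y/r)$ with $\rho\in r\Oo$. We get $F$, constant on the cosets of $r\Oo^n$, such that
\[\lambda(\varepsilon^2r^{-1}\Oo)\subseteq F(\Oo^n)F(\Oo^n)^{-1}\]
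for all these $\lambda$. This is a first-order statement.

Now let $s\models p_\infty$ over $\KK$, and take a member $\lambda$ over $\KK\langle s\rangle$ with $v(\rho)>\Gamma$. Every element of the valuation ring of $\KK\langle s\rangle$ differs from one of $\Oo(\KK)$ by an element of valuation greater than $\Gamma$. So $F$ takes no new values in $\KK\langle s\rangle$. As $r$ is arbitrary, $\lambda$ maps $\KK$ into $G(\KK)$. The restriction is definable by Lemma \ref{types}, is trivial on $\Oo$, and is nontrivial on $r_0^{-2}\Oo$. So $G$ is not reduced.
\end{proof}

In particular, if $G$ is reduced and $d(G)=0$, every admissible family is bounded.

\section{Abelian Groups}\label{s4}

In this section, $A$ is an abelian definable group. For $f:K\to A$, let $\FF_f$ be the admissible family generated by the maps $y\mapsto f(a+\varepsilon y)$, with $a,\varepsilon\in K$.

\subsection{Generalized Jacobians}

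\begin{fact}[Rosenlicht; {\cite[Chapter V]{Se}}]\label{rosenlicht}
Let $\alpha_1,\dots,\alpha_n$ be rational $1$-forms on a smooth projective geometrically integral curve $\mathcal C$ over a field $L$ of characteristic zero. There are a finite $L$-subset $\Sigma\subseteq\mathcal C$, a commutative algebraic group $J$ over $L$, and an $L$-morphism $\jmath$ from $\mathcal C\setminus\Sigma$ to a $J$-torsor, such that each $\alpha_i$ is the pullback of an invariant form $\omega_i$.
\end{fact}

Let $f:K\to A$ and $F:\Oo^n\to A$ be definable over a base $M$. Let $0\ne\lambda\in\mm\cap M$, and let $z\in k^n$ be independent over $M$. We consider two cases.
\begin{itemize}
\item[(a)] $x\in k$, the tuple $(x,z)$ is independent over $M$, and $\kappa=1$.
\item[(b)] $\Gamma$ is divisible, $x=t^\iota\in k((t^{\Gamma\oplus\mathbb Q\iota}))$ with $\iota$ positive infinitesimal, and $\kappa=\lambda$. So $x\models p_0$ over $\KK$.
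\end{itemize}

\begin{prop}\label{abel}
Assume the following.
\begin{enumerate}
\item[(1)] For every $x_0\in x+\lambda x\Oo$ there is $y\in\mm^n$ with $f(x_0)+F(z+y)=f(x)+F(z)$.
\item[(2)] $H_1\le A$ is a tower defined over $M$. If $b$ is an $\FF_f$-point over a base $M_1\supseteq M$, $D\in\DD(M_1)$, and $\kappa D$ kills $b$, then $D$ kills $b+H_1$. (In case (a), $H_1=0$ has this property.)
\end{enumerate}
Then there is a definable subgroup $H\le A$ that is a tower, such that $f$ is constant modulo $H$ on $x+\lambda\mm$ in case (a), and on every ball $x'(1+\mm)$ with $x'$ in some tail for $p_0$ in case (b).
\end{prop}
\begin{proof}
We first construct a curve with differential forms. The relative algebraic closure of $M(k)(x)$ in the ambient Hahn field is an elementary submodel. Take a new independent $\eta_1\in k$, put $x_0=x(1+\lambda\eta_1)$, and choose $y$ as in (1) in that submodel. Extend $\eta_1$ to a finite tuple $\eta$, with $(z,\eta)$ independent and also independent from $x$ in case (a), such that $y$ is algebraic over $L_0(x)$, where $L_0=M(z,\eta)$.

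Let $\partial_0$ be $x\partial_x$ in case (a). In case (b), let it be the derivation that multiplies $t^{\gamma+q\iota}$ by $q$. The derivations $\partial_0,\partial_{z_j},\partial_{\eta_1}$ preserve $\mm$. Put
\[\textstyle D_0=\lambda\partial_0+\sum_jw_j\partial_{z_j}-(1+\lambda\eta_1)\partial_{\eta_1}.\]
Then $D_0x_0=0$. The condition $D_0(z+y)=0$ is a linear system for $w$ whose matrix is congruent to the identity modulo $\mm$. So it has a solution $w\in\Oo^n$, with entries in $L_0(x,y)$.

In case (a), put $s=x$ and $N=1$. In case (b), put $s=t^{\iota/N}$, where $N$ is such that $y\in\dcl(\KK,s)$. Let $\mathcal C$ be the curve with function field $L_0(s,y)$, over the algebraic closure $L$ of $L_0$ in that field. Apply Fact \ref{rosenlicht} to the forms $\alpha_j=w_j\,dx/(\lambda x)$. The generic point of $\mathcal C$ that we have is $\theta(s)$ for a definable function $\theta$. In case (a), $\theta$ is definable over $L\cup\RV$ by Lemma \ref{taylor}(ii).

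Let $Y$ be $x+\lambda\Oo$ in case (a), and a sufficiently small tail in case (b). For $s'\in Y$, the point $\theta(s')$ lies over $s'$ and outside $\Sigma$. The values $x',x_0',y',w'$ of our functions at $\theta(s')$ satisfy $w'\in\Oo^n$ and $f(x_0')+F(z+y')=f(x')+F(z)$.

\begin{claim}
Let $s'\in Y$ be transcendental over $L_0$, with $\partial_{z_j}s'=\partial_{\eta_1}s'=0$. Let $D\in\DD$ vanish on $L_0$, with $Dx'\in\lambda x'R$. Then $D+\sum_j\alpha_j(D\theta(s'))\partial_{z_j}$ kills $f(x')+F(z)$.
\end{claim}
Write $Dx'=c\lambda x'$. The derivation $D+c\sum w_j'\partial_{z_j}-c(1+\lambda\eta_1)\partial_{\eta_1}$ restricts to $cD_0$ on the copy of the function field given by $\theta(s')$. So it kills $x_0'$ and $z+y'$, and hence $f(x')+F(z)$. Since $\partial_{\eta_1}$ kills this element too, the claim follows.

\smallskip
Next we construct a definable subgroup of $J\times A$. Trivialize the torsor and put $\tilde f(s')=(\jmath\theta(s'),f(s'^N))$. Let $\mathcal B$ consist of the balls $s'+\lambda\mm$ in case (a) and $s'(1+\mm)$ in case (b), for $s'\in Y$. Write $\Delta(B)=\Delta(\tilde f,B)$; this does not depend on the trivialization. Let $J\times A$ be an image of a subset of $K^{n'}$, and let $M^\sharp\prec\KK$ be a base containing all parameters so far.

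\begin{claim}
After shrinking the tail in case (b), the following holds. For every $B\in\mathcal B$ and every base, $\Delta(B)\subseteq\sum_l\Delta(B_l)$ for finitely many $B_l\in\mathcal B$ with centres $s_l=x+\lambda\zeta_l$ in case (a), or $s_l=t^{\gamma_l}\zeta_l$ in case (b), where $(\zeta_l)$ is independent over that base.
\end{claim}
Take $\delta_0,\dots,\delta_{n'}\in k$ independent over $M^\sharp$, each a $q$-th power for every $q$. In case (a), Lemma \ref{absorb} gives $i$ with
\[\textstyle\Delta(x+\lambda\delta_i+\lambda\mm)\subseteq\sum_{l\ne i}\Delta(x+\lambda\delta_l+\lambda\mm).\]
As $x$ is generic over $L(\delta)$, we may replace $x$ here by any element of $x+\mm$. In case (b), the lemma gives the same inclusion for the balls $s\delta_l(1+\mm)$. So we may replace $s$ by any element of a tail, and tails are invariant under multiplication by the $\delta_l^{\pm1}$. In both cases, (H) lets us make $\delta$ independent over any base. This proves the claim.

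By the claim, every element of the group $P$ generated by the sets $\Delta(B)$ lies in a sum of such sets with jointly independent centres. By Lemma \ref{absorb}, $n'$ summands suffice. So $P$ is definable. Let $H$ be its projection to $A$, and let $Q=\{q:(0,q)\in P\}$. Then $f$ is constant modulo $H$ on the required balls, and $H/Q$ is a subquotient of $J$.

\smallskip
It remains to show that $Q$ is a tower. By Lemma \ref{descent}, it suffices to show that $m((Q+H_1)/H_1)=0$. Let $q=h(\xi)$ be a point of $Q$ over a base $M_1\supseteq M^\sharp$, and let $D=\partial_{\xi_i}$. Write $(0,q)$ as a sum of elements of sets $\Delta(B_l)$, with $\zeta$ independent over a base $M_2$ containing $M_1$ and $\xi$. Put $b=(b_J,b_A)=\sum_l\tilde f(s_l)$. The group $\Aa(M_2)$ fixes $q$ and is transitive on $\prod B_l$, so there is $\sigma\in\Aa(M_2)$ with $\sigma b=b+(0,q)$.

We have $D\zeta=0$, so $D$ kills $b$. Since $\sigma b_J=b_J$, the derivation $D'=\sigma^{-1}D\sigma\in\DD(M_1)$ kills $b_J$. Put $D_l=D'(\zeta_l)\partial_{\zeta_l}$. By invariance of $\omega_j$,
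\[\textstyle\sum_l\alpha_j(D_l\theta(s_l))=\omega_j(D'b_J)=0.\]
The first claim applies to $\kappa D_l$ and $s_l$. The derivation that it provides also kills $f(s_{l'}^N)$ for $l'\ne l$, so it kills $b_A+F(z)$. Summing over $l$, the terms in $\partial_{z_j}$ cancel. Hence $\kappa\sum D_l$ kills $b_A+F(z)$, and therefore $b_A$. So $\kappa D'$ kills $b_A$. By (2), $D'$ kills $b_A+H_1$. Thus $D$ kills $\sigma b_A+H_1=b_A+q+H_1$, and therefore $q+H_1$.
\end{proof}

\begin{cor}\label{disc}
If $(f,\xi)$ is an arc in $A$ and $u\in\mm\cdot\mm$, then $f$ is constant on $\xi+u\mm$ modulo a definable subgroup that is a tower.
\end{cor}
\begin{proof}
We may assume $u=u_1\lambda$ with monomials $u_1,\lambda\in\mm$. Put $g(y)=f(\xi+u_1y)$. Apply Lemma \ref{absorb} to $n+1$ copies of $g$ at an independent tuple $a$. This gives hypothesis (1) in case (a), for $g$ and $x=a_i$. So the conclusion holds at $\xi+u_1a_i$, which is conjugate to $\xi$.
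\end{proof}

\begin{cor}\label{boundary}
Suppose that $\Gamma$ is divisible, $A$ is reduced and $d(A)=0$. Let $f:K\to A$ be definable. There are a tail $Y$ for $p_0$ and a definable subgroup $H$ that is a tower, such that $f$ is constant modulo $H$ on $x(1+\mm)$ for all $x\in Y$.
\end{cor}
\begin{proof}
Choose an $\FF_f$-point $b_0=\sum g_i(\xi_i)$ for which $m'=\gen(T_{b_0})$ is maximal. Choose $u,\lambda\in\mm$ with $\gen(\lambda uT_{b_0})=m'$. By Corollary \ref{disc}, the map $F'(z)=\sum g_i(\xi_i+uz_i)$ is constant modulo a tower $H_1$.

We check (2). Let $b$ be an $\FF_f$-point, and let $\omega\in T_b$ satisfy $\lambda\omega=0$. Inside $T_{b+F'(z)}$, consider $\omega$ together with $m'$ generators of $T_{F'(z)}$. One of these elements is redundant. It must be $\omega$, since $\gen(\lambda T_{F'(z)})=m'$ by Lemma \ref{points}(iii). So $\omega\in T_{F'(z)}$, and $\omega$ vanishes in $T_{b+H_1}$.

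For (1), apply Proposition \ref{max} to $\FF_f$, with $\lambda\in\varepsilon\mm$. By Lemma \ref{flow}, (1) holds at $x=t^\gamma\zeta$ whenever $(\zeta,z)$ is independent. Every tail contains such elements, so (1) belongs to $p_0$. Now apply Proposition \ref{abel}.
\end{proof}

\subsection{Abelian Groups Are Towers}

Given a presentation of a group $G$, let $\FF(G)$ be the admissible family generated by its lines. A definable subquotient $G'$ of $G$ inherits a presentation with the same number of field variables. The members of $\FF(G')$ are then images of members of $\FF(G)$.

\begin{thm}\label{abelian}
Every definable abelian group is a tower.
\end{thm}
\begin{proof}
Take a counterexample $A$ and a presentation with $j$ field variables. Put $\FF=\FF(A)$, and let $m_\FF$ be the maximum of $\gen(T_b)$ over $\FF$-points. Choose these so that $(m(A),d(A),j,m_\FF)$ is lexicographically least. If a subgroup $H$ is a tower, then $A/H$ is again a counterexample.

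By Lemma \ref{nonreduced}, applied with $H=\lambda(K)$, the group $A$ is reduced. Suppose $d(A)>0$. Then some arc has infinite depth. By Corollary \ref{disc}, there is a uniform map $g$ of infinite depth that is constant modulo a tower $H$. For any point $b$, the module $T_{b+H}$ is the quotient of $T_{b+g(a)}$ by a submodule that is not torsion. So $d(A/H)<d(A)$, a contradiction.

Thus $d(A)=0$, and $\gamma=\gamma(\FF)$ is finite. We have $j\geq 1$, and $m_\FF>0$ by Lemma \ref{descent}.

\begin{claim}
There is a tower $H\le A$ such that, for every $0\neq\varepsilon\in\pp$, some uniform member of $\FF$ of depth at least $\gamma-v(\varepsilon)$ is constant modulo $H$.
\end{claim}
If $\Gamma$ is a $\mathbb Z$-group, $\gamma$ is attained, and the claim follows from Corollary \ref{disc}. Let $\Gamma$ be divisible, and let $s\models p_0$. Over $\KK\langle s\rangle$ there is a uniform member whose depth is infinitesimally close to $\gamma$. After replacing $s$ by a root, it has the form $\Phi(s,\cdot)$, with $\Phi$ definable over a base $M$.

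Take $y_0,\dots,y_n,\delta_0,\dots,\delta_n\in k$ independent over $M$, with each $\delta_l$ a $q$-th power for every $q$. By Lemma \ref{absorb}, there is $i$ such that
\[\textstyle\Delta\big(\Phi(\cdot,y),s\delta_i(1+\mm)\big)\subseteq\sum_{l\ne i}\Delta\big(\Phi(\cdot,y_l),s\delta_l(1+\mm)\big)\]
for $y=y_i$. By genericity, this holds for all $y\in y_i+\mm$. It remains true when $s$ is replaced by any element of a tail.

Apply Corollary \ref{boundary} to the maps $\Phi(\cdot,y_l)$ with $l\ne i$ and to $x\mapsto\Phi(x,y_i+x)$. Let $H$ be the sum of the resulting towers. For $x$ in a tail and $x'\in x(1+\mm)$, we get
\[\Phi(x,y_i+x')\equiv\Phi(x',y_i+x')\equiv\Phi(x,y_i+x)\pmod H.\]
So $y\mapsto\Phi(x,y_i+x+x^2y)$ is constant modulo $H$. Its depth tends to $\gamma$ as $v(x)$ tends to $0$. This proves the claim.

\smallskip
Let $b$ be an $\FF$-point. Choose $\varepsilon\in\pp$ with $t^\gamma\in\varepsilon\pp$ and $\gen(\varepsilon T_{b+H})=\gen(T_{b+H})$. Take $g$ from the claim, for a value about $v(\varepsilon)/2$. Let $U=T_{b+g(a)}$, and let $\omega$ be the image of $\partial_a$. Since $t^\gamma U=0$, the order of $\omega$ shows that $\omega\notin\varepsilon U$.

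Express $\omega$ in terms of at most $m_\FF$ generators of $U$. The coefficient of least valuation divides $\varepsilon$ and the other coefficients. So $\varepsilon(U/R\omega)$ is generated by fewer than $m_\FF$ elements. As $T_{b+H}$ is a quotient of $U/R\omega$, we get $\gen(T_{b+H})<m_\FF$. This contradicts minimality.
\end{proof}

\section{Arbitrary Groups}\label{s5}

We reduce to the abelian case by two kinds of linear representation, one over $K$ and one on a subquotient of $K^n$.

\subsection{The Adjoint Representation}

\begin{prop}\label{adjoint}
Let $G$ be reduced, with $d=d(G)>0$. There is a definable homomorphism $G\to\GL_d(K)$ whose kernel $C$ satisfies $d(C/Z(C))<d$.
\end{prop}
\begin{proof}
Freezing coordinates, we find a point $f(\xi)$ with $\xi\in k^d$ and free tangent module of rank $d$. By Lemma \ref{points}(ii), $F(z)=f(\xi+uz)$ is injective on $\Oo^d$, for $0\ne u\in\mm$. Put $\varphi_z(y)=F(z+y)F(z)^{-1}$.

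Let $b=h(\zeta)$ be any point, with $(\zeta,z)$ independent. By maximality of $d$, there are $\lambda\ne0$ and $E_i\in\sum R\partial_{z_j}$ such that $\lambda\partial_{\zeta_i}+E_i$ kills $b^{-1}F(z)$. By Lemma \ref{flow}, for small $y$,
\begin{equation}\label{germ}
h(\zeta+y)h(\zeta)^{-1}=\varphi_z(\chi(y)).
\end{equation}
Here $\chi$ is definable and differentiable at $0$, with partial derivatives $E_i(z)/\lambda$.

Fix an independent $z_0$. Given $c\in G$, choose $(z,z')$ independent over a base containing $c$ and $z_0$. Use (\ref{germ}) to pass from $\varphi_{z_0}$ to $\varphi_{z'}$, from $c\varphi_{z'}c^{-1}$ to $\varphi_z$, and from $\varphi_z$ to $\varphi_{z_0}$. This gives $c\varphi_{z_0}c^{-1}=\varphi_{z_0}\circ\chi_c$ near $0$, for a unique germ $\chi_c$, which is differentiable at $0$. So $\Ad(c)=\chi_c'(0)$ is a definable homomorphism. Let $C$ be its kernel.

Let $c\in C$, and let $b=h(\zeta)$ be a point over a base containing $c$. The germs (\ref{germ}) for $h$ and $ch$ have the same derivative. So one derivation $\lambda\partial_{\zeta_i}+E_i$ kills both $b^{-1}F(z)$ and $(cb)^{-1}F(z)$. Hence $\lambda\partial_{\zeta_i}$ kills $b^{-1}cb$, and $T_{b^{-1}cb}$ is torsion.

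If $d(C)<d$, we are done. Otherwise choose $F$ anew, with values in $C$. Apply Lemma \ref{reduced} to the family generated by the restrictions of the maps $F^{-1}cF$, $c\in C$, to coordinate lines. We get $\gamma$ such that $t^\gamma$ annihilates the tangent module of $F(z)^{-1}cF(z)$ whenever $z$ is independent over a base containing $c$. Then $c$ commutes with $\varphi_z(t^\gamma\pp^d)$.

Let $z_0$ be any independent tuple, and let $z$ be independent over an elementary base containing $z_0$. By (\ref{germ}), $\varphi_{z_0}(w\Oo^d)\subseteq\varphi_z(w'\Oo^d)$ for nonzero monomials $w$ and $w'\in t^\gamma\pp$. By (H), we can make $z$ independent over a base containing any given $c$, while keeping this inclusion. So $\varphi_{z_0}(w\Oo^d)\subseteq Z(C)$.

Thus the image of $F(z_0)$ in $C/Z(C)$ has torsion tangent module. By the relations $\lambda\partial_{\zeta_i}+E_i$, the same holds for every point of $C/Z(C)$.
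\end{proof}

\subsection{Groups of Bounded Depth}

Let $G$ and its presentation be defined over a countable model $M_0$, which all bases will contain. Suppose that $\FF=\FF(G)$ is bounded. Fix a positive $\gamma_0\in\Gamma(M_0)$ with $t^{\gamma_0}\in\pp$ and $\gamma(\FF)\le2\gamma_0$. For rational $s>0$, let $[s]\in M_0$ have valuation $s\gamma_0$, rounded down if necessary. Put
\[\mu_G(s)=\max\{\gen([s]T_b): b\text{ an $\FF$-point}\},\qquad s_1(G)=\sup(\{0\}\cup\{s:\mu_G(s)>0\}).\]

\begin{prop}\label{layer}
Let $s_1(G)/2<\theta'<\theta$ be rational. There are $M_0$-definable normal subgroups $V$ and $C$, with $V$ abelian, such that:
\begin{enumerate}
\item[(i)] for every arc $(f,a)$ of a member of $\FF$ and every $y\in[\theta]\Oo$, the element $f(a+y)f(a)^{-1}$ lies in $V$ and is centralized by $C$; in particular $s_1(G/V)\le\theta$;
\item[(ii)] $G/C$ is a subquotient of some $\GL_l(K)$;
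\item[(iii)] $\mu_{G/V}(s)\ge\mu_G(s')$ whenever $s<s'<\theta'$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\eta>0$ with $\theta'+8\eta<\theta$. Put $\varepsilon=[\eta]$, $w=[\theta']$ and $w_1=\varepsilon^5w$, and take $F$ over $M_0$ from Proposition \ref{max}. Note that $w^2\in t^{\gamma(\FF)}\pp$.

Consider the pairs $(f,a)$ with $f\in\FF$ and $a$ generic over the field generated by $M_0$ and the parameters of $f$. They form a type-definable set containing all arcs. Such a pair has the same type as $(f,a+\varepsilon z)$ for an independent $z$. Apply Lemma \ref{deep} to the arc of $y\mapsto f(a+\varepsilon y)$ at $z$. It shows that $y\mapsto f(a+w_1y)f(a)^{-1}$ is a homomorphism on $\Oo$, and that all conjugates of its values lie in $\VV(w)$. By compactness, the hypersurfaces involved have degree at most some $e$.

Let $\Lambda$ be the family of all homomorphisms $y\mapsto cf(a+w_1y)f(a)^{-1}c^{-1}$, with $f\in\FF$, such that all conjugates of their values lie in $\VV(w)$ with a hypersurface of degree at most $e$. This family is $M_0$-definable and invariant under conjugation. By Lemma \ref{deep}(iii), the set $X$ of its values lies in the definable abelian group $Z(C_G(X))$.

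Let $V$ be generated by the groups $\lambda(\varepsilon^2\mm)$, for $\lambda\in\Lambda$. By Lemma \ref{absorb}, it is the union of the sums of $n$ of them. So $V$ is definable, abelian and normal, and $V\subseteq\VV(w)$.

\smallskip
\emph{Construction of $C$.} Apply Proposition \ref{max} and Lemma \ref{flow} in $Z(C_G(X))$ to the family generated by $\Lambda$. They give $V\subseteq\lambda_1(\mm)+\dots+\lambda_n(\mm)$ for some $\lambda_i\in\Lambda$ defined over $M_0$. So $V\cong P'/P$ for definable subgroups $P\le P'\le K^n$. By Lemma \ref{taylor}(iii), $\mm$ acts on $V$. Applying the same lemma to graphs, the $\lambda\in\Lambda$ and the conjugations by $G$ commute with this action.

Let $W'$ be the $\Oo$-module $\mm P'$, and let $W=\{x\in W':\mm x\subseteq P\}$. Then $W'/W$ is the quotient of $\mm V$ by its $\mm$-torsion, and $G$ acts $\Oo$-linearly on it. Let $C$ be the kernel of this action. It centralizes $\mm\cdot\mm V$, which contains $\lambda(\varepsilon^3\Oo)$ for all $\lambda\in\Lambda$. This gives (i).

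Let $\alpha$ be an $\Oo$-linear automorphism of $W'/W$. On each finitely generated submodule of $W'$, which is free, $\alpha$ lifts to a matrix. By Fact \ref{modules}(i), one matrix $a$ lifts it on all of $W'$. Let $a'$ lift $\alpha^{-1}$. Whitehead's matrix
\[\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-a'&1\end{pmatrix}\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\]
lies in $\GL_{2n}(K)$, stabilizes $W'\oplus W'$ and $W\oplus W$, and induces $\alpha\oplus\alpha^{-1}$. Consider all invertible matrices that stabilize these two modules and induce a block diagonal map whose first block comes from $G$. They form a definable group that maps onto $G/C$. This gives (ii).

\smallskip
\emph{Proof of (iii).} Write $s'=s+3\eta'$ and $u=[\eta']$. Take $F_1$ from Proposition \ref{max} for $u$. Let $b=F_1(\xi)$, with $\xi$ independent over a base containing a point that witnesses $\mu_G(s')$. Then $\gen([s+2\eta']T_b)\ge\mu_G(s')$.

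Let $D\in\sum R\partial_{\xi_i}$ kill $Vb$, and put $\sigma=\exp(uD)$. Then $g=\sigma(b)b^{-1}$ lies in $V\subseteq\VV(w)$. Take a $\sigma$-stable base $M_1$ containing $\xi$ and $g$, and take $z$ independent over it and fixed by $\sigma$. We have $gF(z)=F(z+y)$ with $y\in w\mm^n$. Let $\tau$ be $\sigma$ followed by the Taylor automorphism over $M_1$ that sends $z$ to $z+y$. Then $\tau$ fixes $b^{-1}F(z)$, so $\log\tau$ kills it.

Now $\log\tau$ agrees with $uD$ on $\xi$ and sends $z$ into $w\Oo^n$. So $uD\in wT_{F(z)}$ inside $T_{b^{-1}F(z)}$. By the choice of $F_1$, we have $uT_{F(z)}\subseteq T_b$ there. Hence $u^2D\in wT_b$.

It follows that multiplication by $u^2$ induces a surjection $T_{Vb}\to u^2T_b/wT_b$. So $[s]T_{Vb}$ maps onto $[s+2\eta']T_b/wT_b$. By Nakayama's lemma, the latter needs at least $\mu_G(s')$ generators.
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{main}
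Every definable group is a tower.
\end{thm}
\begin{proof}
Call a definable group \emph{bad} if it is not a tower. Choose a bad $G$ and a presentation with $j$ field variables so that $(m(G),d(G),j)$ is lexicographically least. Every bad subquotient of $G$ has the same triple.

By Theorem \ref{abelian}, the quotient of a bad group by a definable abelian normal subgroup is bad. So $G$ is reduced, by Lemma \ref{nonreduced}. If $d(G)>0$, then the group $C/Z(C)$ of Proposition \ref{adjoint} is bad and contradicts minimality. So $d(G)=0$, and $\FF(G)$ is bounded. By Lemma \ref{descent}, every bad subquotient $G'$ satisfies $t^{\gamma(\FF(G'))}\in\pp$.

Consider the field generated over $k$ by the parameters of $G$ and its presentation, and by a nonzero element of $\mm$, which we take to be a uniformizer if there is one. Its relative algebraic closure is an elementary submodel whose value group has finite rational rank. Let $M_0$ be a countable elementary submodel of it containing the parameters. Then $\Gamma(M_0)$ has finitely many archimedean classes.

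Replace $G$ by a bad $M_0$-definable subquotient for which the class of $\gamma_0=\gamma(\FF(G))$ is least. Then $s_1(G')>0$ for every bad $M_0$-definable subquotient $G'$. We will find one with $s_1(G')=0$.

Let $r=\max_{s>0}\mu_G(s)$ and $s_r=\sup\{s:\mu_G(s)=r\}>0$. Suppose $s_1(G)\ge2s_r$, and apply Proposition \ref{layer} with $\theta\le\frac34s_1(G)$. The quotient $G/V$ is bad, has the same $r$ and $s_r$, and has $s_1(G/V)\le\frac34s_1(G)$. After finitely many such steps, we may assume that $s_1(G)<2s_r$. Choose rationals
\[s_1(G)/2<\theta'<\theta<a<s_r,\]
and let $C$ be given by Proposition \ref{layer}. Applying that proposition repeatedly, we also find an $M_0$-definable normal subgroup $H$, with a definable abelian series, such that $s_1(G/H)<a-\theta$. So $H$ is a tower.

Fix a rational $\eta$ with $0<\eta<a-\theta$, and take $F$ from Proposition \ref{max} for $\varepsilon=[\eta]$.

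\begin{claim}
Let $c\in C$, and let $b=h(\xi)$ be an $\FF(G)$-point over a base containing $c$. Then $[2\eta]$ annihilates the tangent module of $Hb^{-1}cb$.
\end{claim}
Let $D=\partial_{\xi_i}$. By Proposition \ref{layer}(i), $[\theta]D$ kills $b^{-1}cb$. Take $z$ independent over a large base, and choose $E,E'\in\sum R\partial_{z_j}$ such that $\varepsilon D+E$ kills $b^{-1}F(z)$ and $\varepsilon D+E'$ kills $(cb)^{-1}F(z)$. We have
\[b^{-1}cb=\big(b^{-1}F(z)\big)\big((cb)^{-1}F(z)\big)^{-1}.\]
So for $\lambda\in R$, the derivation $\lambda\varepsilon D$ kills $b^{-1}cb$ if and only if $\lambda(E-E')$ kills $F(z)$. The same equivalence holds in $G/H$. In particular, $[\theta](E-E')=0$ in $U=T_{F(z)}$.

By the definition of $r$, we have $\gen([\eta]U)\le r$. By the choice of $F$, and since $\mu_G(a)=r$, we have $\gen([a-\eta]U)\ge r$. So $U$ is the sum of $r$ cyclic modules of length greater than $(a-\eta)\gamma_0$ and a module annihilated by $[\eta]$. Hence $[\eta](E-E')\in[a-\theta]U$. This submodule vanishes in $T_{HF(z)}$. Therefore $[2\eta]D$ kills $Hb^{-1}cb$, which proves the claim.

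\smallskip
Let $(f,\xi)$ be an arc of a member of $\FF(C)$, let $y\in[7\eta]\Oo$, and put $g=f(\xi+y)f(\xi)^{-1}$. By Lemma \ref{deep}(i), $g\in\VV([4\eta])$. Given $c\in C$, take $b=F(z)$ over a base containing $g$ and $c$. Then $g=\sigma(b)b^{-1}$, where $\sigma$ fixes this base and $\log\sigma\in[4\eta]\DD$. By the claim, $\sigma$ fixes $Hb^{-1}cb$. This says that $g$ commutes with $c$ modulo $H$.

Let $\bar C=C/(C\cap H)$ and $G'=\bar C/Z(\bar C)$. We have shown that $\mu_{G'}(7\eta)=0$ for all small $\eta$, so $s_1(G')=0$. But $G/C$, $C\cap H$ and $Z(\bar C)$ are towers, so $G'$ is bad. This is a contradiction.
\end{proof}

\begin{cor}\label{local}
Fix formulas that interpret a family of groups in valued fields. There are an integer $p_0$ and a finite list of formulas with the following property. In every non-archimedean local field of residue characteristic at least $p_0$, every group in the family is a tower, and the subgroups, algebraic groups and maps witnessing this are defined by formulas from the list.
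\end{cor}
\begin{proof}
Otherwise an ultraproduct of counterexamples is a group that is not a tower, interpretable in a henselian field of equicharacteristic zero whose value group is a $\mathbb Z$-group.
\end{proof}

\end{document}
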